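\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Fc{{\mathcal F}}
\def\Jc{{\mathcal J}}
\def\Sc{{\mathcal S}}
\def\eps{\varepsilon}
\def\ebf{\mathbf{e}}
\def\Pr{\textup{P}}
\DeclareMathOperator{\E}{E}
\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{keywords}{Keywords}

\begin{document}

\title{Eventual monotonicity of expected travel times in first-passage percolation on the integer lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In first-passage percolation on $\Z^d$, the expected travel time from the origin to the $n$th point on an axis grows linearly in $n$. Whether it is increasing, even for large $n$, is a question that goes back to Hammersley and Welsh. We prove that its successive differences converge to the time constant, for every $d\ge2$ and in every lattice direction. We assume only that the expectations are finite and that the mass at the bottom of the weight distribution is below the percolation threshold. The proof compares optimization over the whole lattice with optimization confined to a slab. It rests on an estimate showing that a geodesic rarely admits a long detour at bounded extra cost.

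\begin{keywords}
First-passage percolation, monotonicity, time constant, stability of geodesics.
\end{keywords}
\end{abstract}

\section{Introduction}

First-passage percolation was introduced by Hammersley and Welsh~\cite{HW}, and much of its theory is derived from subadditivity. Subadditivity shows that the expected travel time from the origin to the $n$th point on an axis is asymptotically linear in $n$. It gives no information on the sign of the difference between two successive terms. Hammersley and Welsh conjectured that the expectation is non-decreasing, for paths kept between the hyperplanes through their endpoints, and van den Berg~\cite{vdB} showed that this can fail for small $n$. The question whether the expected travel time on the full lattice is increasing for all large $n$ has remained; see the surveys~\cite{How04,ADH}. It is the subject of this paper.

Affirmative answers are known in special situations. Alm and Wierman~\cite{AW} used path crossings to treat certain restricted travel times in the plane. Howard~\cite{How01} considered a rotation invariant model, and Ahlberg~\cite{A1d} used regeneration on one-dimensional graphs. On $\Z^d$, Gou\'er\'e~\cite{Gou} obtained monotonicity when the weights lie in a sufficiently short interval bounded away from zero. For general light-tailed weights, the bounds of Alexander~\cite{Alex} give monotonicity only over steps of order $\sqrt n\log n$. In the plane, and for continuous weights, the differences can also be reached through the Busemann limits of Damron and Hanson~\cite{DH}. These require differentiability of the asymptotic shape, which a recent preprint~\cite{OAI} establishes for Gamma weights on $\Z^2$. We use neither planarity nor any regularity of the shape.

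Our approach has a loose parallel in Ahlberg's study of cone-like subgraphs~\cite{Acone}. There, paths confined to a cylinder of large but fixed width are shown to be almost as fast as unrestricted ones, and confined pieces are then joined together. The same paper examines stability under resampling of weights. Here we confine the \emph{change} in a geodesic when one fresh layer is inserted in the lattice. If the optimal change can be confined to a slab of fixed width, then the changes caused by many distant layers can be added up. In this way the time constant controls a single difference.
\\

Assign i.i.d.\ non-negative weights $\tau_e$ to the edges of the $\Z^d$ lattice, where $d\ge2$. For a path $\Gamma$ let $T(\Gamma)$ be the sum of its weights, and let $T(x,y)$ be the infimum of $T(\Gamma)$ over paths from $x$ to $y$. Write $Y$ for the minimum of $2d$ independent weights, and $r$ for the bottom of the support of $\tau_e$. Our standing assumption is
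\begin{equation}\label{eq:ass}
\E[Y]<\infty\quad\text{and}\quad\Pr(\tau_e=r)<p_c(d),
\end{equation}
where $p_c(d)$ is the critical probability for bond percolation. Under~\eqref{eq:ass} there is a norm $\mu$ on $\R^d$, the \emph{time constant}, such that $\E[T(0,nz)]/n\to\mu(z)$ for every $z\in\Z^d$; see~\cite{Kes}.

\subsection{Convergence of successive differences}

\begin{thm}\label{thm:main}
Let $d\ge2$ and assume~\eqref{eq:ass}. For every $z\in\Z^d\setminus\{0\}$
$$
\lim_{n\to\infty}\Big(\E\big[T(0,(n+1)z)\big]-\E\big[T(0,nz)\big]\Big)=\mu(z).
$$
In particular, $\E[T(0,nz)]$ is strictly increasing for all large $n$.
\end{thm}

The moment condition is sharp, since the expectations are infinite without it. The second condition in~\eqref{eq:ass} holds for every distribution without an atom at $r$, and atoms elsewhere are allowed. When $r=0$ it is exactly the condition for $\mu$ to be non-zero. Section~\ref{sec:discussion} lists the cases that are not covered.

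\subsection{Stability of geodesics}

Let $\gamma$ be the geodesic from $0$ to $x$, with ties broken as in Section~\ref{sec:geo}. A \emph{bypass} of $\gamma$ is a self-avoiding path that joins two distinct vertices of $\gamma$ and has no other vertex, and no edge, on $\gamma$. Its \emph{span} is the set of edges of $\gamma$ between these two vertices. Its \emph{excess} is its travel time minus that of its span, and it is \emph{$K$-tight} if the excess is at most $K$. The confinement needed for Theorem~\ref{thm:main} comes from the following estimate.

\begin{thm}\label{thm:stab}
Let $d\ge2$ and assume~\eqref{eq:ass}. For every $K<\infty$ and $\eps>0$ there is $R<\infty$ such that the following holds when $\|x\|$ is large. The expected number of edges of $\gamma$ that belong to the span of a $K$-tight bypass spanning at least $R$ edges is at most $\eps\|x\|$.
\end{thm}

The proof moves weight from one part of the geodesic to another. Modification of weights along geodesics goes back to van den Berg and Kesten~\cite{vdBK}, and is used to study competing geodesics in~\cite{DEP}. We also use a count of coarse-grained paths in the manner of~\cite{GK,Alex}. Comparing two consecutive distances through a single layer, and averaging over its position, is close to the argument of~\cite{Gou}.

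\subsection{Notation}

We write $\|\cdot\|$ for the $\ell^1$-norm. A \emph{walk} may repeat vertices and edges, and its travel time counts multiplicities. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Outline of the paper}

Section~\ref{sec:prel} collects the results we quote and some estimates for sums along a geodesic. Theorem~\ref{thm:stab} is proved in Section~\ref{sec:stab}, and Theorem~\ref{thm:main} is derived from it in Section~\ref{sec:layer}. We close with some remarks on the assumptions.

\section{Preliminary observations}\label{sec:prel}

Fix $h>0$ and $M<\infty$. Call an edge \emph{low} if $\tau_e\le r+h$ and \emph{high} if $r+2h<\tau_e\le M$. By~\eqref{eq:ass} we may choose $h$ and $M$ so that an edge fails to be high with probability less than $p_c(d)$. Let $\rho\in(0,\infty)$ be the probability of being high divided by that of being low.

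We quote five results.
\begin{enumerate}[(i)]
\item $\E|T(0,x)-\mu(x)|=o(\|x\|)$ as $\|x\|\to\infty$ \cite[Theorem~2]{Acone}.
\item The endpoints of an edge $e$ are joined by $2d$ edge-disjoint paths of length at most $9$. Fix such paths, and let $Z_e$ be the least of their travel times. Then $\Pr(Z_e>9s)\le9^{2d}\,\Pr(Y>s)$, so $Z_e$ is integrable \cite[Lemma~6 and the proof of Proposition~7]{Acone}.
\item For each $\eps>0$ there are $c,C$ such that $\Pr\big(T(0,y)<\mu(y)-\eps s\big)\le Ce^{-cs}$ whenever $s\ge\|y\|$ \cite{AHRE}.
\item There is $\kappa>0$ with the following property. Call a self-avoiding path with $L$ edges \emph{poor} if fewer than $\kappa L$ of them are high. Then a poor path with $L$ edges starts at the origin with probability at most $Ce^{-cL}$. This is~\cite[Proposition~5.8]{Kes}, applied to the indicators of high edges.
\item Mark the sites of $\Z^d$ independently with probability $q$. The largest number of marks in a connected set of $L$ sites containing the origin has mean at most $Cq^{1/d}L$ \cite{Mar}.
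\end{enumerate}
Put $\alpha:=h\kappa$. A self-avoiding path with $L$ edges that is not poor has travel time at least $\alpha L$.

\subsection{Geodesics and bypasses}\label{sec:geo}

Give each edge an independent uniform variable $\xi_e\in(0,1)$. The \emph{cost} of a walk is the pair $(\sum\tau_e,\sum\xi_e)$, and costs are compared lexicographically. By~(iv), any two vertices are almost surely joined by a unique cheapest path, which we call \emph{the geodesic}. Subpaths of geodesics are geodesics. A path remains the geodesic if weights on it are decreased, or if weights off it are increased.

Let $\pi$ be a self-avoiding path and $\Gamma$ a walk with the same endpoints. Cutting $\Gamma$ at its visits to $\pi$ splits it into edges of $\pi$ and \emph{excursions}. An excursion has a span, defined as for a bypass and empty if its ends agree. If the ends differ, it contains a bypass with the same span. Each edge of $\pi$ is either used by $\Gamma$ or lies in the span of an excursion. Summing costs over the pieces gives the following.

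\begin{lma}\label{lma:dec}
The path $\pi$ is the geodesic if and only if no bypass is cheaper than its span. In that case, if $T(\Gamma)\le T(\pi)+K$, then the travel time of each excursion of $\Gamma$ exceeds that of its span by at most $K$.
\end{lma}

\subsection{Sums along a geodesic}

Let $\gamma=(v_0,\ldots,v_N)$ be the geodesic from $0$ to $x$, and put $n=\|x\|$. Edge number $i$ joins $v_{i-1}$ and $v_i$.

\begin{lma}\label{lma:sums}
There is a constant $C_0$ such that the following hold.
\begin{enumerate}[(a)]
\item $\E[N;N>C_0n]=o(n)$.
\item Suppose that for each site $v$ the event $A_v$ is determined by the edges within distance $L\ge1$ of $v$, and has probability at most $q$. Then
$$
\E\big[\#\{v\in\gamma:A_v\};\,N\le C_0n\big]\,\le\,CL^dq^{1/d}n.
$$
\item Suppose that $X_e\ge0$ is a non-decreasing function of the weights within a fixed distance $L$ of $e$, and otherwise depends only on variables independent of the environment. Then $\E\sum_{e\in\gamma}X_e\le C_L\,n\sup_e\E[X_e]$.
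\end{enumerate}
\end{lma}

\begin{proof}
Either $\gamma$ is poor or $N\le T(0,x)/\alpha$. Thus (a) follows from (i) and (iv) once $\alpha C_0>2\mu(\ebf_1)$. For (b), split $\Z^d$ into $CL^d$ sublattices on each of which the events are independent, and apply (v).

For (c), let $Q_e$ be the set of edges within distance $L$ of $e$. Given all other variables, the event that $\gamma$ uses an edge of $Q_e$ is decreasing in the weights of $Q_e$. By Harris' inequality,
$$
\E[X_e;e\in\gamma]\,\le\,\E[X_e]\,\Pr(\gamma\cap Q_e\ne\emptyset).
$$
The last probabilities sum to at most $C_L\E[N]$, and $\E[N]\le Cn$ by (a).
\end{proof}

We record two consequences. By (iv) and (b),
\begin{equation}\label{eq:poor}
\E\big[\#\{v\in\gamma:\text{a poor path with $L$ edges starts at }v\};\,N\le C_0n\big]\,\le\,Ce^{-cL}n.
\end{equation}
Since $\tau_e\le Z_e$ for $e\in\gamma$, part (c) gives
\begin{equation}\label{eq:heavy}
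\lim_{\Lambda\to\infty}\ \sup_{x\ne0}\ \frac1n\,\E\sum_{e\in\gamma}\tau_e1_{\{\tau_e>\Lambda\}}=0.
\end{equation}

\section{An estimate for long bypasses}\label{sec:stab}

In this section we prove Theorem~\ref{thm:stab}. We may assume that $K\ge M$, and we fix an integer $J$ with $Jh>K+1$. Constants may depend on $K$. Distances along $\gamma$ are measured by the numbering of its edges.

\subsection{Raising and lowering weights}

We generate the weight of an edge that is low or high from three independent variables. These are a low value $\tau_e^-$ and a high value $\tau_e^+$, each with the appropriate conditional law, and a bit that selects between them. The bit equals $1$, and selects $\tau_e^+$, with odds $\rho$. To \emph{raise} or \emph{lower} the edge is to change its bit. This changes the weight by the \emph{gap} $\tau_e^+-\tau_e^-\in[h,M]$.

Let $\Fc$ be generated by $\gamma$ and by all variables other than the bits on $\gamma$. The bypasses and their costs are $\Fc$-measurable. By Lemma~\ref{lma:dec}, given $\Fc$ the vector $\sigma$ of bits on $\gamma$ has the law
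$$
\nu(\sigma)\,\propto\,\rho^{|\sigma|},\qquad\sigma\in\Omega.
$$
Here $|\sigma|$ is the number of ones, and $\Omega$ is the set of vectors for which no bypass is cheaper than its span. The set $\Omega$ is closed under lowering.

Our first lemma shows that long tight bypasses have few endpoints.

\begin{lma}\label{lma:anchor}
Call a vertex of $\gamma$ an $R$-anchor if it is an endpoint of a $K$-tight bypass spanning at least $R$ edges. For fixed integers $R\ge L\ge J/\kappa$, the expected number of $R$-anchors is at most
$$
C\big(L^{J+1}/R+e^{-cL}\big)n+o(n).
$$
\end{lma}

\begin{proof}
We count the anchors $v_u$ at which a bypass begins; those at which one ends are treated symmetrically. By~\eqref{eq:poor} we may assume that $u\ge L$ and that the $L$ edges preceding $v_u$ do not form a poor path. Lower the last $J$ high edges among them. The resulting vector $\sigma'\in\Omega$ has two properties. A $K$-tight bypass spanning at least $R$ edges begins at $v_u$, and no $K$-tight bypass spans all the $L$ edges preceding $v_u$.

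If $u<u'$ both have these properties in the same $\sigma'$, then $u'-u\notin[L,R]$. Otherwise the bypass from $v_u$ would violate the second property at $u'$. So at most $2LN/R$ indices have both properties. Each pair $(\sigma',u)$ arises from at most $L^J$ vectors $\sigma$, and $\nu(\sigma)=\rho^J\nu(\sigma')$. The conditional expectation of our count is therefore at most $2\rho^JL^{J+1}N/R$.
\end{proof}

For a low edge $i$ of $\gamma$, let $\lambda(i)$ be the least size of the span of a bypass that becomes cheaper than its span when $i$ is raised. Set $\lambda(i)=\infty$ if there is no such bypass. Put $B:=2J+6$ and
$$
\beta_k:=\frac1n\,\E\,\#\big\{i:\ 2^kk^{-B}<\lambda(i)\le2^kk^B\big\}.
$$
For each value of $\lambda(i)$, the sum of $1/\log k$ over those $k\ge2$ for which $i$ is counted is bounded by a constant. Hence $\sum_{k\ge2}\beta_k/\log k\le C$. Since $\sum1/(k\log k)$ diverges, we conclude that for all $k_0$ and $\eta>0$ there is $k_1$, independent of $x$, such that
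\begin{equation}\label{eq:scale}
\min_{k_0\le k\le k_1}k\beta_k\,\le\,\eta.
\end{equation}

\subsection{Windows and cells}

Fix $\delta\in(0,1)$. Let $b:=\lceil\delta^{-2}\rceil$, and choose $\theta>0$ with $(1+\theta)^{bJ}\le2$. An integer $A$, depending on $\delta$, will be chosen in Lemma~\ref{lma:roomy}. For an integer $k$ put
$$
\ell:=2^k,\qquad m:=\ell k^{-B},\qquad R_k:=\ell k^B,\qquad t:=Ak.
$$
The four lemmas below hold for all $k$ larger than some number depending on $\delta$, and then for all $n$ larger than some number depending on $k$. Constants $C$ do not depend on $\delta$ or $k$.

Cut $\gamma$ into consecutive \emph{windows} of $\ell$ edges, leaving a remainder of fewer than $\ell$ edges. Split $[h,M]$ into $k^2$ intervals of equal length. A low or high edge has \emph{class} $s$ if its gap lies in the $s$th interval. Let $q_s$ be the probability that a gap lies in this interval, and let $g_s$ be its left endpoint.

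A low edge of $\gamma$ is \emph{free} if, after raising it, no bypass whose span contains it and has size at most $m$ is cheaper than its span. For $\sigma\in\Omega$ this means that $\lambda(i)>m$. Changing one bit affects freeness only within distance $m$.

A \emph{cell} is a pair $(W,s)$ of a window and a class. Let $N_1=N_1(W,s)$ be the number of high edges of class $s$ in $W$, and $N_0=N_0(W,s)$ the number of free ones. The \emph{mass} of a family of cells is the sum of their values $N_1$. A cell is \emph{regular} if
$$
q_s\ge k^{-3},\qquad\delta q_s\ell\le N_1\le q_s\ell/\delta,\qquad N_0\le N_1/\delta.
$$
It is \emph{strained} if it is regular and $\rho N_0>(1+\theta)N_1$. For a regular cell,
\begin{equation}\label{eq:slow}
\text{changing at most $2t+2$ bits changes $N_0$ and $N_1$ by }O(k^{4-B})N_1.
\end{equation}
Since $B\ge8$, a product of $O(t)$ factors of the form $1+O(k^{4-B})$ tends to $1$ as $k\to\infty$.

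\begin{lma}\label{lma:irr}
The expected mass of the cells that are not regular is at most $C\delta n$.
\end{lma}

\begin{proof}
Let $e\ne e'$ be edges of a path $\pi$. Consider the event that $\pi$ would be the geodesic if $\tau_e$ and $\tau_{e'}$ were set to $r+h$. It is independent of these two weights and of their gaps. It holds when $\gamma=\pi$ and both edges are high, and it implies $\gamma=\pi$ when both are low. Therefore
$$
\Pr\big(\gamma=\pi,\ e\text{ and }e'\text{ are high of class }s\big)\,\le\,(\rho q_s)^2\,\Pr(\gamma=\pi).
$$
The same argument applies to a single edge. Thus $\E[N_1\,|\,\gamma]\le\rho q_s\ell$, and $\E[N_1^2\,|\,\gamma]\le C(q_s\ell)^2$ when $q_s\ge k^{-3}$.

It follows that, given $\gamma$, the classes with $q_s<k^{-3}$ have expected mass at most $\rho N/k$. The remaining cells with $N_1>q_s\ell/\delta$ have expected mass at most $C\delta N$. The cells with $N_1<\delta q_s\ell$ have mass at most $\delta N$, and so do those with $N_1<\delta N_0$.
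\end{proof}

Call a window \emph{covered} if it is contained in the span of a $K$-tight bypass. In a cell that is not strained, lowering edges costs little probability, and it increases the excess of every such bypass.

\begin{lma}\label{lma:unstrained}
The expected mass of the regular cells that are not strained, and whose window is covered, is at most $C\delta n$.
\end{lma}

\begin{proof}
Condition on $\Fc$ and fix $(W,s)$. Let $\Sc\subset\Omega$ be the event that the cell is of this kind, and let $G$ be the least excess of a bypass whose span contains $W$. On $\Sc$ we have $0\le G\le K$.

Take $\sigma\in\Sc$ and $u\le bJ$. Lower a uniformly chosen set of $u$ high edges of the cell, and call the result $\sigma'$. When $k$ is large,
$$
G(\sigma')\in I_u:=[\,ug_s,\ ug_s+K+1\,].
$$
The lowered edges are free in $\sigma'$, so $\sigma'$ has at most $\binom{N_0(\sigma')}{u}$ preimages. Each has probability $\rho^u\nu(\sigma')$, and leads to $\sigma'$ with probability $1/\binom{N_1(\sigma)}{u}$. The cell is not strained in $\sigma$, so~\eqref{eq:slow} gives
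$$
\nu(\Sc)\,\le\,2(1+\theta)^u\,\nu(G\in I_u)\,\le\,4\,\nu(G\in I_u).
$$
The intervals $I_J,I_{2J},\ldots,I_{bJ}$ are disjoint, because $Jg_s>K+1$. Hence $\nu(\Sc)\le4/b\le4\delta^2$. Multiply by $q_s\ell/\delta$ and sum over cells.
\end{proof}

It remains to show that strained cells are rare. A set of $t$ free edges of a cell $(W,s)$ is \emph{admissible} if, after raising them, $W$ is still the geodesic between its own endpoints. A strained cell is \emph{roomy} if at least half of its sets of $t$ free edges are admissible, and \emph{cramped} otherwise. The next lemma depends on the polynomial growth of the lattice.

\begin{lma}\label{lma:roomy}
If $A$ is large enough, the expected mass of the roomy cells is at most $2\delta n$.
\end{lma}

\begin{proof}
Put $a:=\lceil\delta n/\ell\rceil$. Let $E$ be the event that $N\le C_0n$ and that at least $a$ windows have a roomy cell. By Lemma~\ref{lma:sums}(a), it suffices to show that $\Pr(E)\to0$. Condition on everything except the bits within distance $C_0n$ of the origin.

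Given a bit configuration in $E$, select the first $a$ such windows and one roomy cell in each. In each selected cell raise a uniformly chosen admissible set. In the resulting configuration every window of $\gamma$, and also the remainder, is the geodesic between its endpoints. Indeed, raising edges outside a window cannot destroy this property.

The new configuration and the endpoints of these pieces thus determine $\gamma$. Each endpoint has at most $(2\ell+1)^d$ positions given the previous one. So, given the new configuration, there are at most $\exp(C_1kn/\ell)$ possibilities for $\gamma$ and the selected cells, where $C_1$ depends only on $d$ and $C_0$.

Fix one possibility. In each selected cell the original value of $N_1$ is then known, and the raised set is one of $\binom{N_1+t}{t}$ sets. It was chosen with probability at most $2/\binom{N_0}{t}$, where $\rho N_0>(1+\theta)N_1$. Undoing the change multiplies the probability of the configuration by $\rho^{-t}$. For large $k$ the product of these three numbers is at most $3(1+\theta)^{-t}$. Summing over new configurations,
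$$
\Pr(E)\,\le\,\exp(C_1kn/\ell)\,\big(3(1+\theta)^{-Ak}\big)^{a}.
$$
This tends to zero if $A\delta\log(1+\theta)>2C_1$ and $k$ is large.
\end{proof}

In a cramped cell, raising $t$ edges is likely to make some bypass cheaper than its span. We show that a single raise then does so with probability at least of order $1/t$. To disregard very long bypasses, we compensate each raise by lowering an edge in a nearby window.

\begin{lma}\label{lma:cramped}
The expected mass of the cramped cells is at most $C\delta n+C_\delta(k\beta_k+k^{-1})n$, where $C_\delta$ does not depend on $k$.
\end{lma}

\begin{proof}
Call a free edge \emph{critical} if raising it makes cheaper than its span some bypass with an endpoint within distance $b\ell$ of the edge. Before the raise this bypass is $K$-tight, since $K\ge M$. So a critical edge $i$ either has $m<\lambda(i)\le R_k$, or lies within distance $b\ell$ of an $R_k$-anchor. Lemma~\ref{lma:anchor} with $L=k^2$ gives
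\begin{equation}\label{eq:crit}
\E\,\#\{\text{critical edges}\}\,\le\,\big(\beta_k+Cbk^{-4}\big)n.
\end{equation}

Group the windows into blocks of $b$ consecutive windows, the last block possibly shorter. For each block and class that has a strained cell, set aside one for which the ratio $Q:=N_0/N_1$ is least. The cells set aside have mass at most $\delta N+\ell/\delta$. Every other cramped cell $(W,s)$ has a partner: a strained cell $(W',s)$ in the same block with $W'\ne W$ and $Q(W',s)\le Q(W,s)$.

Condition on $\Fc$ and fix $W$, $W'$ and $s$; we drop $s$ from the notation. Let $\Sc\subset\Omega$ be the event that the cell of $W$ is cramped and that the cell of $W'$ is a partner. For $\sigma\in\Sc$, choose uniformly distinct free edges $i_1,\ldots,i_t$ in the first cell and, independently, distinct high edges $j_1,\ldots,j_{t+2}$ in the second. For $0\le u\le t$, obtain $\sigma^u$ from $\sigma$ by raising $i_1,\ldots,i_u$ and lowering $j_1,\ldots,j_{u+2}$.

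\emph{Step 1: with probability at least $1/4$ there is $u<t$ such that $\sigma^u\in\Omega$ and $i_{u+1}$ is critical in $\sigma^u$.} If $\sigma^t\in\Omega$, then $\{i_1,\ldots,i_t\}$ is admissible, since restoring the edges of $W'$ only raises weights off $W$. Thus $\sigma^t\notin\Omega$ with probability at least $1/2$. Two of the edges $i_1,\ldots,i_t$ are within distance $m$ with probability $O(t^2m/N_0)$, which is at most $1/4$ for large $k$.

Suppose that $\sigma^t\notin\Omega$ and that no two of these edges are within distance $m$. As $\sigma^0\in\Omega$, there is $u<t$ with $\sigma^u\in\Omega$ and $\sigma^{u+1}\notin\Omega$. The edge $i_{u+1}$ is free in $\sigma^u$. Since $\Omega$ is closed under lowering, raising it in $\sigma^u$ makes some bypass cheaper than its span, and this span contains $i_{u+1}$.

The span cannot contain all of $W'$. If it did, its travel time would differ from that in $\sigma$ by at most
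$$
(u+1)(g_s+Mk^{-2})-(u+2)g_s\,\le\,tMk^{-2}-h\,<\,0.
$$
So the bypass has an endpoint within distance $b\ell$ of $i_{u+1}$, and this edge is critical.

\emph{Step 2: the law of $\sigma^u$ is dominated by $\nu$.} Fix $u<t$, a vector $\sigma'\in\Omega$ and an edge $i$. We count the tuples $(i_1,\ldots,i_u,j_1,\ldots,j_{u+2})$ that lead from some $\sigma\in\Sc$ to $\sigma^u=\sigma'$. Each tuple determines $\sigma$, and $\nu(\sigma)=\rho^2\nu(\sigma')$.

The edges $i_1,\ldots,i_u$ are high in $\sigma'$. Each of $j_1,\ldots,j_{u+2}$ is free in $\sigma'$, unless it is among the at most $m$ edges of $W'$ within distance $m$ of $W$. Both cells are strained, so by~\eqref{eq:slow} their four counts agree, up to factors $1+O(k^{4-B})$, in $\sigma'$ and in all its preimages. Evaluating the counts at any one preimage, we obtain for large $k$
\begin{align*}
\sum_{\sigma\in\Sc}\nu(\sigma)\,N_1(W)\,\Pr\big(\sigma^u=\sigma',\,i_{u+1}=i\,\big|\,\sigma\big)\;
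&\le\;2\rho^2\nu(\sigma')\,\frac{N_1(W)^{u+1}\,N_0(W')^{u+2}}{N_0(W)^{u+1}\,N_1(W')^{u+2}}\\
&=\;2\rho^2\nu(\sigma')\,Q(W')\Big(\frac{Q(W')}{Q(W)}\Big)^{u+1}\;\le\;\frac{2\rho^2}{\delta}\,\nu(\sigma').
\end{align*}

Sum this over $u<t$, over $\sigma'\in\Omega$, and over the edges $i$ of the cell $(W,s)$ that are critical in $\sigma'$. By Step~1,
$$
\E\big[N_1(W,s);\,\Sc\,\big|\,\Fc\big]\,\le\,\frac{8\rho^2t}{\delta}\,\E\big[\#\{\text{critical edges of class $s$ in }W\}\,\big|\,\Fc\big].
$$
Finally, sum over the at most $b$ choices of $W'$ and over all cells, and apply~\eqref{eq:crit}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:stab}}]
Fix $\delta$. Choose $k_0$ so large that the four lemmas apply for $k\ge k_0$ and that $C_\delta/k_0\le\delta$. Let $k_1$ be given by~\eqref{eq:scale} with $\eta=\delta/C_\delta$. For each $x$ pick $k\in[k_0,k_1]$ with $k\beta_k\le\eta$. Only finitely many values of $k$ are used, so the lemmas apply when $n$ is large. Together they show that the expected number of high edges in covered windows is at most $C\delta n$.

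A window that is not poor has at least $\kappa\ell$ high edges. By~\eqref{eq:poor}, after increasing $k_0$ if necessary, the covered windows contain at most $C\delta n$ edges in expectation.

Now let $R:=R_{k_1}$, and consider an edge in the span of a $K$-tight bypass spanning at least $R$ edges. It lies in a covered window, or in the remainder, or within distance $\ell$ of an $R_k$-anchor. By Lemma~\ref{lma:anchor} with $L=k^2$, the expected number of edges of the last kind is at most $Ck^{-4}n$. The total is at most $C\delta n$ when $k_0$ is large, and $\delta$ was arbitrary.
\end{proof}

\section{Convergence of successive differences}\label{sec:layer}

Fix $z\ne0$; constants may now depend on $z$. Write $\mu=\mu(z)$ and $a_n=\E[T(0,nz)]$, and let $\gamma$ be the geodesic from $0$ to $nz$. The earlier estimates apply with $x=nz$, and we enlarge $C_0$ accordingly. Since the time constant is a norm, there is a linear function $f$ on $\R^d$ with
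$$
f(z)=1\quad\text{and}\quad\mu\,|f(y)|\le\mu(y)\quad\text{for all }y.
$$

\subsection{Inserting a layer}

Let $\omega=(\tau_e,\xi_e)_e$ be the environment. For $j\in\{0,\ldots,n-1\}$ we define a new environment $\omega^j$. Edges with both ends in $\{f\le j\}$ keep their variables. Edges with both ends in $\{f>j\}$ are translated by $z$, together with their variables. All other edges of the new lattice receive fresh variables, independently for each $j$, and they form the \emph{seam} of $\omega^j$. The edges between $\{f\le j\}$ and $\{f>j\}$ form the seam of $\omega$.

Both environments have the original law. They agree off their seams, up to the translation, and the two seams are independent. The same pair can therefore be generated by starting from $\omega^j$ and removing a layer. Let $\gamma^j$ be the geodesic from $0$ to $(n+1)z$ in $\omega^j$. Travel times of walks are always taken in the environment to which the walk belongs.

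We transport $\gamma$ to $\omega^j$ by the map $y\mapsto y+z1_{\{f(y)>j\}}$. The images of the ends of a seam edge are at distance at most $\|z\|+1$. Join them by a fixed shortest lattice path, and replace each edge $e$ of this path by the path realizing $Z_e$ in $\omega^j$. This produces a walk $\Psi_j$ from $0$ to $(n+1)z$. In the same way, the map $y\mapsto y-z1_{\{f(y)>j\}}$ transports $\gamma^j$ to a walk $\Phi_j$ from $0$ to $nz$ in $\omega$.

Let $U_j$ be the total travel time of all the replacements, in both directions. Since $T(\gamma^j)\le T(\Psi_j)$ and $T(\gamma)\le T(\Phi_j)$, we have
\begin{equation}\label{eq:transport}
T(\Psi_j)\le T(\gamma^j)+U_j\quad\text{and}\quad T(\Phi_j)\le T(\gamma)+U_j.
\end{equation}
Fix $w_0\ge1$ so large that $f$ changes by at most $w_0$ along any edge, and that both seams and all replacements lie in $\{|f-j|\le w_0\}$.

\begin{lma}\label{lma:visits}
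Let $V_j$ be the number of vertices of $\gamma$ in $\{|f-j|\le w_0\}$. For every $\eps>0$ there is $\Lambda$ such that $\sum_j\E[V_j;V_j>\Lambda]\le\eps n$ for all large $n$.
\end{lma}

\begin{proof}
Fix a small $\delta>0$ and a large integer $L$. For each integer $0\le a<\lfloor n/L\rfloor$, choose a subpath of $\gamma$ inside the slab $\{aL<f<(a+1)L\}$ along which $f$ increases by at least $L-2w_0$. Call this crossing \emph{fast} if its travel time is below $(\mu-\delta)L$.

Put $L':=\lceil\mu L/\alpha\rceil$. A fast crossing either begins with a poor path of $L'$ edges, or has fewer than $L'$ edges. In the latter case its displacement $y$ satisfies $\mu(y)\ge\mu(L-2w_0)$, so its travel time is below $\mu(y)-\delta L/2$. By (iii) and (iv), its first vertex is thus the site of an event of range $L'$ and probability at most $Ce^{-cL}$, with constants depending on $\delta$. By Lemma~\ref{lma:sums}, the expected number of fast crossings is at most $\delta n/L$ when $L$ and then $n$ are large.

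Call a level $j$ \emph{busy} if $V_j>\Lambda$. There are at most $CN/\Lambda$ busy levels. Let $S$ be the set of points at which $f$ is within $(L+1)w_0$ of a busy level. If $\Lambda$ is large, the expected number of slabs that meet $S$ is at most $\delta n/L$. Let $X$ be the total weight of the edges of $\gamma$ with both ends in $S$. The crossings of the other slabs use none of these edges. Since $a_n/n\to\mu$,
$$
\E[X]\,\le\,a_n-(\mu-\delta)L\big(\lfloor n/L\rfloor-2\delta n/L\big)\,\le\,C\delta n.
$$

Consider a vertex $v_i$, with $i\le N-L$, at which $f$ is within $w_0$ of a busy level. The next $L$ edges of $\gamma$ lie in $S$, and they have travel time at least $\alpha L$ unless they form a poor path. Each edge belongs to at most $L$ such subpaths. So at most $X/\alpha$ of these vertices are not followed by a poor path. By~\eqref{eq:poor}, the sum in the lemma is at most $C(\delta+e^{-cL})n+o(n)$.
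\end{proof}

\begin{lma}\label{lma:ui}
For every $\eps>0$ there is $K$ such that $\sum_j\E[U_j;U_j>K]\le\eps n$ for all large $n$.
\end{lma}

\begin{proof}
For an edge $e$ in the $j$th seam of $\omega$, let $Z_{j,e}$ be the travel time of its replacement. This is a sum of at most $\|z\|+1$ variables of the kind described in (ii), so these variables are uniformly integrable. Moreover, $Z_{j,e}$ is a non-decreasing function of the weights of $\omega$ near $e$, and otherwise depends only on fresh weights.

For any $\Lambda'$ and $\Lambda$, the replacements in $\Psi_j$ take time at most
$$
\Lambda'\Lambda+\Lambda'V_j1_{\{V_j>\Lambda\}}+\sum_{e}Z_{j,e}1_{\{Z_{j,e}>\Lambda'\}},
$$
where the sum is over the seam edges of $\gamma$. Each edge lies in boundedly many seams. By Lemma~\ref{lma:sums}(c), we can choose $\Lambda'$ so that the expectations of the last terms sum over $j$ to at most $\eps n/8$. By Lemma~\ref{lma:visits}, we can then choose $\Lambda$ so that the same holds for the middle terms.

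The replacements in $\Phi_j$ obey the same bounds, as we see by generating the pairs from the longer environment. Thus $\sum_j\E[(U_j-K/2)_+]\le\eps n/2$ for some $K$. The lemma follows, since $U_j1_{\{U_j>K\}}\le2(U_j-K/2)_+$.
\end{proof}

\subsection{Comparison between lattice and slabs}

Let $w>w_0$ be an integer. Call an edge of $\omega$ \emph{far from $j$} if both its ends lie in $\{f\le j-w\}$, or both lie in $\{f>j+w\}$. The far edges of $\omega^j$ are the images of these. Let $H_j$ be the event that $\gamma$ and $\gamma^j$ use the same far edges. On $H_j$, the optimal response to the new layer is confined to a slab.

\begin{prop}\label{prop:local}
For every $\eps>0$ there is $w$ such that $\sum_j\E[U_j;H_j^c]\le\eps n$ for all large $n$.
\end{prop}

\begin{proof}
By Lemma~\ref{lma:ui} it suffices to show that, for each $K$, we can make $\sum_j\Pr(U_j\le K,H_j^c)$ an arbitrarily small multiple of $n$.

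Suppose that $U_j\le K$ and that $H_j$ fails. Then some far edge is used by exactly one of $\gamma$ and $\Phi_j$. Hence $\Phi_j$ has an excursion $\eta$ from $\gamma$, with span $I$, such that $\eta\cup I$ contains a far edge. By~\eqref{eq:transport} and Lemma~\ref{lma:dec}, we have $T(\eta)\le T(I)+K$.

The connected set $\eta\cup I$ must meet $\{|f-j|\le w_0\}$. Otherwise it lies on one side of the seam and appears, with the same costs, in both environments. Then $I$ and $\eta$ would be subpaths of $\gamma$ and of $\gamma^j$ respectively, with the same endpoints, and each would be cheaper than the other.

Let $v$ be an endpoint of $\eta$, and let $D$ be the largest distance from $v$ to a vertex of $\eta\cup I$. Then
$$
D\ge D_0:=\fr{}{}\hspace{0pt}\frac{w-w_0}{2w_0}\quad\text{and}\quad|f-j|\le3w_0D\ \text{ on }\eta\cup I.
$$
Let $\Lambda>1$ and $R$ be constants, and take $w$ so large that $D_0\ge\max\{\Lambda R,3K/\alpha\}$. We claim that one of the following holds.
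\begin{enumerate}[(a)]
\item $|I|\ge D/\Lambda$, so that $I$ is the span of a $K$-tight bypass and $|I|\ge R$.
\item A poor path with $D$ edges starts at $v$.
\item The edges of $I$ with weight above $\alpha\Lambda/3$ have total weight at least $\alpha D/3$.
\end{enumerate}
Indeed, if $|I|<D/\Lambda$ then $\eta$ contains a self-avoiding path with $D$ edges starting at $v$. If this path is not poor, then $T(I)\ge\alpha D-K\ge2\alpha D/3$. The edges of weight at most $\alpha\Lambda/3$ account for at most $\alpha D/3$ of this.

Define a measure on $\R$, not depending on $j$, by placing the following masses at $f(v_i)$ for each $i$:
\begin{itemize}
\item $\Lambda$, if edge $i$ is in the span of a $K$-tight bypass spanning at least $R$ edges;
\item the sum of those $D'\ge D_0$ for which a poor path with $D'$ edges starts at $v_i$;
\item $3/\alpha$ times the weight of edge $i$, if this weight exceeds $\alpha\Lambda/3$.
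\end{itemize}
In each of the three cases, the interval $[j-3w_0D,j+3w_0D]$ has mass at least $D$. By the Vitali covering lemma, the number of integers $j$ that admit such an interval is at most a constant times the total mass.

On the event $\{N\le C_0n\}$, whose probability tends to $1$, the expected total mass can be made an arbitrarily small multiple of $n$. First choose $\Lambda$ by~\eqref{eq:heavy}, then $R$ by Theorem~\ref{thm:stab}, and finally $w$ by~\eqref{eq:poor}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
Fix $\eps>0$ and let $w$ be given by Proposition~\ref{prop:local}. Define a walk $\Gamma_j$ in $\omega^j$ to be $\gamma^j$ on $H_j$, and $\Psi_j$ otherwise. In either case it uses each far edge of $\gamma$ once, and no other far edge. By~\eqref{eq:transport},
\begin{equation}\label{eq:one}
\E\big[T(\Gamma_j)-T(\gamma)\big]\,\le\,a_{n+1}-a_n+\E[U_j;H_j^c].
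\end{equation}

Let $\Jc$ be a residue class modulo $4w$ in $\{0,\ldots,n-1\}$. Insert the seams of all the environments $\omega^j$, $j\in\Jc$, at the same time, so that a vertex $y$ moves to $y+z\,\#\{j\in\Jc:j<f(y)\}$. The resulting environment has the original law. Between the seams that precede and follow seam $j$, it is a translate of $\omega^j$.

In this environment, collect the edges of $\gamma$ that are far from every $j\in\Jc$. Add, for each $j\in\Jc$ and with multiplicities, the edges of $\Gamma_j$ that are not far from $j$. At each vertex this collection agrees with a translate of $\gamma$ or of a single $\Gamma_j$. Its vertices of odd degree are therefore $0$ and $(n+|\Jc|)z$, and it contains a path between them. Taking the expectation of its total weight gives
$$
a_{n+|\Jc|}\,\le\,a_n+\sum_{j\in\Jc}\E\big[T(\Gamma_j)-T(\gamma)\big].
$$
Since $a_n/n\to\mu$, we have $a_{n+|\Jc|}-a_n=\mu|\Jc|+o(n)$. Summing over the $4w$ residue classes and using~\eqref{eq:one}, we obtain
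$$
\mu n-o(n)\,\le\,n(a_{n+1}-a_n)+\eps n.
$$

For the opposite inequality we remove layers. Start from one environment and its geodesic from $0$ to $(n+1)z$. For each $j$, remove the layer at $j$ and give the resulting seam fresh variables. The pair so obtained has the law of $(\omega^j,\omega)$. In the shortened environment, take the geodesic on $H_j$ and the walk $\Phi_j$ otherwise. By~\eqref{eq:transport}, the expected travel time of this walk is at most $a_n+\E[U_j;H_j^c]$. Removing all the layers of a residue class at once, and combining the walks as above, yields
$$
a_{n+1-|\Jc|}\,\le\,a_{n+1}+\sum_{j\in\Jc}\big(a_n-a_{n+1}+\E[U_j;H_j^c]\big).
$$
Summation over residue classes gives $n(a_{n+1}-a_n)\le\mu n+\eps n+o(n)$. As $\eps$ was arbitrary, $a_{n+1}-a_n\to\mu$.
\end{proof}

\section{Remarks on the assumptions}\label{sec:discussion}

Apart from ensuring that $\mu$ is a norm, the condition $\Pr(\tau_e=r)<p_c(d)$ enters only through (iv), which supplies a positive density of edges that can be lowered. We do not treat distributions with a larger atom at $r$. If $r=0$, the time constant then vanishes. If $r>0$ and the atom is large enough, the asymptotic shape has flat pieces~\cite{DL}, and geodesics in those directions use a vanishing proportion of high edges.

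Theorem~\ref{thm:main} concerns large $n$, and we have not sought a rate of convergence. It does not decide whether $\E[T(0,n\ebf_1)]$ is non-decreasing for \emph{every} $n$ on the full lattice.

\end{document}
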